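\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pf}{Pf}
\newcommand{\fp}{\mathrm{f.p.}\!}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\wt}{\widetilde}
\newcommand{\kk}{\mathbf k}
\newcommand{\psum}{\sideset{}{^\pm}\sum}

\begin{document}

\title[The Ising susceptibility at the critical temperature]
{On the asymptotics of the Ising susceptibility at the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain the complete asymptotic expansion of the magnetic susceptibility of the
square-lattice Ising model on both sides of the critical temperature. This proves the
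conjecture of Orrick, Nickel, Guttmann and Perk: the scaling part contains no logarithms,
and the rest is a series in $\tau^l\ln^p|\tau|$, $p^2\le l$, with the same coefficients in the
two phases. We express all coefficients of the scaling part through moments of the
Painlev\'e III scaling functions. We also expand the spin-spin correlation function to all
orders, uniformly in the temperature and the direction. On the diagonal, this is a complete
uniform expansion of a Toeplitz determinant with an emerging Fisher-Hartwig singularity.
The proof combines a Pfaffian formula with differential identities for form factor integrals.
\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma_x=\pm1$, $x=(M,N)\in\mathbb Z^2$, be the spins of the nearest-neighbor Ising model
with unit couplings and zero field, in the plus state at inverse temperature $\beta$. Denote by
$C(x)$ the expectation of $\sigma_0\sigma_x$, and set
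\begin{equation}\label{xi}
s=\sinh2\beta,\qquad \tau=\frac{s^{-1}-s}2,\qquad
\xi=|1-s^{-4}|^{1/4}=\sqrt2\,s^{-1/2}|\tau|^{1/4}(1+\tau^2)^{1/8}.
\end{equation}
Thus $\tau>0$ above the critical temperature and $\tau<0$ below it. An index $\pm$ will refer
to the sign of $\tau$. The square $\mathcal M^2$ of the spontaneous magnetization is $0$ for
$\tau>0$ and $\xi$ for $\tau<0$. Our subject is the behavior, as $\tau\to0$, of the (reduced)
susceptibility $\chi=\chi(0)$, where
\[
\chi(\kk)=\sum_{x\in\mathbb Z^2}e^{i\kk\cdot x}\left(C(x)-\mathcal M^2\right),\qquad
\kk\in\mathbb R^2 .
\]

The diagonal correlation $C(n,n)$ is an $n\times n$ Toeplitz determinant. For $s>1$ its symbol
is $(1-s^{-2}z^{-1})^{1/2}(1-s^{-2}z)^{-1/2}$, and at $s=1$ the symbol acquires a
Fisher-Hartwig jump with parameter $-1/2$. Much of the theory of Toeplitz determinants grew out
of this example (see \cite{DIKrev}). The leading term at $s=1$ is a special case of the
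Fisher-Hartwig formula \cite{Ehr,DIK}, and asymptotics uniform as $s\to1$ were found in
\cite{CIK}. The susceptibility involves all distances and all directions at once, and no closed
formula for it is known.

The terms of orders $|\tau|^{-7/4}$ and $|\tau|^{-3/4}$ in $\chi$ were found by Barouch, McCoy,
Tracy and Wu \cite{BMW,WMTB}. For rigorous treatments of the underlying scaling limit, see
\cite{PT,Tr,Pa,CIM}. The constant term and the term $\tau\ln|\tau|$ were computed in
\cite{KAP,Kong}. In 2001, Orrick, Nickel, Guttmann and Perk \cite[(1.15)--(1.18)]{ONGP}
conjectured the form of the entire expansion, on the basis of series with more than $300$ terms.
Chan, Guttmann, Nickel and Perk \cite{CGNP} refined the conjecture. They isolated, to high
precision, new constants in the scaling part, the first of which they called $C_{6\pm}$. They
expected these to be of Painlev\'e type but could not identify them. Even the absence of
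logarithms in the divergent part of $\chi$ is listed as unproved in \cite[Section 2.1]{CGNP}.

Here we prove the conjecture and compute the scaling part. Recall the scaling functions
\begin{equation}\label{Phi}
\Phi_\pm(r)=\psum_n\frac1{n!}\int_{\mathbb R^n}e^{-r\sum_j\cosh\theta_j}\,\Delta(\theta)\,
\frac{d\theta}{(2\pi)^n},\qquad
\Delta(\theta)=\prod_{j<k}\tanh^2\frac{\theta_j-\theta_k}2 ,
\end{equation}
where $\sum^+$ runs over odd $n\ge1$, and $\sum^-$ over even $n\ge0$. They can be written in
terms of a solution of the Painlev\'e III equation \cite{WMTB,MTW}. We have $\Phi_+(\infty)=0$
and $\Phi_-(\infty)=1$, so that $\mathcal M^2=\xi\Phi_\pm(\infty)$. As $r\to0$, the functions
$\Phi_\pm$ have expansions in $r^{l-1/4}\ln^pr$ (see Lemma \ref{small}). Define the moments
\begin{equation}\label{nu}
\nu_k^\pm=-\,\fp\int_0^\infty(r/2)^{2-2k}\,\Phi_\pm'(r)\,dr,\qquad k=0,1,\dots
\end{equation}
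The finite part is the constant term in the expansion of the integral over $(\ep,\infty)$ as
$\ep\to0$. In particular, $\nu_0^\pm>0$ and $\nu_1^\pm=-\Phi_\pm(\infty)$.

\begin{theorem}\label{main}
As $\tau\to\pm0$, the susceptibility has the asymptotic expansion
\begin{equation}\label{aschi}
\chi\sim C_{0\pm}|\tau|^{-7/4}s^{-1/2}\sum_{j=0}^\infty f_j^\pm\tau^{2j}
+\sum_{l=0}^\infty\ \sum_{0\le p\le\sqrt l}b_{lp}\,\tau^l\ln^p|\tau| ,
\end{equation}
where the $b_{lp}$ do not depend on the sign of $\tau$, and $C_{0\pm}=2\sqrt2\,\pi\nu_0^\pm$.
Each $f_j^\pm$ is a linear combination of the ratios $\nu_k^\pm/\nu_0^\pm$, $0\le k\le j$, with
computable rational coefficients which do not depend on the sign of $\tau$. In particular,
\begin{gather}
f_0^\pm=1,\qquad f_1^\pm=\frac12,\qquad f_2^\pm=-\frac1{12},\qquad
f_3^\pm=\frac{647}{15360}-\frac75\,C_{6\pm},\label{first}\\
C_{6\pm}=\frac{\nu_2^\pm-\nu_1^\pm-2\nu_3^\pm}{1152\,\nu_0^\pm}.\label{C6}
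\end{gather}
For fixed $\kk\notin2\pi\mathbb Z^2$, the function $\chi(\kk)$ has an expansion consisting of the
second series in \eqref{aschi} only, with coefficients that depend on $\kk$ but not on the sign
of $\tau$.
\end{theorem}

\begin{remark}
The case $\kk=(\pi,\pi)$, $\tau>0$, is the conjecture \cite[(1.16)]{ONGP} for the
antiferromagnet. The values \eqref{first} are those found numerically in \cite{ONGP,CGNP}. The
theory with two nonlinear scaling fields of Aharony and Fisher \cite{AF} predicts
$f_2^\pm=-31/384$ (see \cite[Section 2.1]{CGNP}). Thus the theorem proves that this theory
fails at relative order $\tau^4$.
\end{remark}

\begin{remark}
Formula \eqref{C6} identifies the constants of \cite{CGNP}. A low-precision evaluation of
\eqref{C6} from the short-distance series of \cite{WMTB} gives $0.1183$ and $4.545$. The values
in \cite{CGNP} are $C_{6+}=0.118322\dots$ and $C_{6-}=4.545306\dots$ This check is not used below.
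\end{remark}

\begin{remark}
We claim only that the series are asymptotic, and we give no closed formula for the $b_{lp}$. We
do not consider the other lattices studied in \cite{CGNP}.
\end{remark}

Theorem \ref{main} rests on a uniform expansion of $C(x)$. Define $q\in(-1,1)$ and a signed mass
$m$ by
\begin{equation}\label{qm}
s=\prod_{n=0}^\infty\left(\frac{1-q^{2n+1}}{1+q^{2n+1}}\right)^2,\qquad
m=\frac{4\sqrt2\,q}{1-q^2}.
\end{equation}
Near zero, $\tau$, $q$ and $m$ are odd analytic functions of one another, and
\begin{equation}\label{tauq}
\tau=4q+16q^3+56q^5+160q^7+\cdots .
\end{equation}
Write $x=|x|(\sin\vp,\cos\vp)$ and $r=|m||x|$.

\begin{theorem}\label{corr}
There are linear differential operators $\cD_0=1,\cD_1,\cD_2,\dots$, the same for both signs of
$\tau$, such that for every $J\ge1$
\begin{equation}\label{asC}
C(x)=\xi\sum_{j=0}^{J-1}m^{2j}(\cD_j\Phi_\pm)(r,\vp)+O\left(|x|^{-2J-1/4}e^{-r/20}\right),
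\end{equation}
uniformly in $x\in\mathbb Z^2\setminus\{0\}$ and in small $\tau\ne0$. Each $\cD_j$ is a finite
sum of operators $r^{-2k}\cos(4n\vp)P(r\partial_r)$, where $0\le k\le j$, $n\in\mathbb Z$, and
$P$ is a polynomial with rational coefficients. In particular,
\begin{equation}\label{D1}
\cD_1\Phi=-\frac18\left(\Phi''+\frac{\Phi'}r\right)
+\frac{\cos4\vp}{96}\left(4\Phi''-\frac{4\Phi'}r-r\Phi'\right).
\end{equation}
\end{theorem}

\begin{remark}
For $x=(n,n)$, \eqref{asC} extends the transition asymptotics of \cite{CIK} for the Ising symbol
to all orders. Letting $\tau\to0$ at fixed $x$, we obtain a complete expansion of the critical
correlation function in every direction. It begins with
\[
\mathrm{const}\cdot|x|^{-1/4}\left(1+\frac{3\cos4\vp-1}{128|x|^2}+\cdots\right),
\]
in agreement with the known row and diagonal formulae \cite{MW}. Corrections to the scaling
limit were studied earlier in \cite{WMTB,Kong}.
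\end{remark}

The proof is arranged as follows. In Section \ref{rep} we represent $C(x)$ both as a finite
Pfaffian and as a series of integrals in which the lattice enters through one exponential factor.
In Section \ref{diff} we derive differential identities that reduce the expansion of this factor
to derivatives of $\Phi_\pm$. In Section \ref{regions} the Pfaffian gives an expansion of $C(x)$
for $|x|\lesssim|m|^{-1/10}$, and the integrals give an expansion whenever $|x|$ exceeds a fixed
positive power of $1/|m|$. The division into short and long distances goes back to
\cite{WMTB,KAP}, and the form of the first expansion at fixed $x$ is discussed in \cite{ONGP}.
The new point is that the two expansions hold, to every order, in overlapping regions. In Section
\ref{match} we match them and sum over $x$.

\section{Representations of the correlation function}\label{rep}

\subsection{A Pfaffian}
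Place the spins on the faces of a large rectangle $\Lambda$ of the dual lattice, with spin $+1$
outside. Attach four indices $(y,\alpha)$, $\alpha=1,\dots,4$, to each vertex $y$ of $\Lambda$.
For a horizontal edge $e$ starting at $y$, put $e'=(y,1)$, $e''=(y+(1,0),2)$. For a vertical
edge, put $e'=(y,3)$, $e''=(y+(0,1),4)$. Given edge weights $\mathbf t=(t_e)$, let $A(\mathbf t)$
be the antisymmetric matrix with the block
\[
A_0=\begin{pmatrix}0&1&-1&-1\\-1&0&1&-1\\1&-1&0&1\\1&1&-1&0\end{pmatrix}
\]
at each vertex, with $A_{e'e''}=-A_{e''e'}=t_e$, and with no other nonzero entries. We use the
classical identity (\cite{MPW}, \cite[Chapter V]{MW})
\begin{equation}\label{Z}
\frac{\Pf A(\mathbf t)}{\Pf A(0)}=Z(\mathbf t):=\sum_P\prod_{e\in P}t_e ,
\end{equation}
where $P$ runs over the sets of edges with even degree at every vertex.

Let $A$ be the matrix with all $t_e$ equal to $t=e^{-2\beta}$. On the whole lattice its symbol
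$\hat A(\phi)$, $\phi\in[-\pi,\pi]^2$, is obtained from $A_0$ by replacing the entries $12$, $21$,
$34$, $43$ with $1+te^{i\phi_1}$, $-1-te^{-i\phi_1}$, $1+te^{i\phi_2}$, $-1-te^{-i\phi_2}$. A
direct calculation gives
\begin{equation}\label{det}
\det\hat A=t(1-t^2)(\mu^2+\zeta_1^2+\zeta_2^2),\qquad
\zeta_j=2\sin\frac{\phi_j}2,\qquad \mu=\sqrt2\,(s^{-1/2}-s^{1/2}).
\end{equation}
Here $\mu=m+O(m^3)$ is an odd analytic function of $m$. The adjugate matrix $H(\phi)$ of
$\hat A(\phi)$ satisfies
\begin{equation}\label{H}
H_{11}=2it\sin\phi_2,\qquad H_{33}=-2it\sin\phi_1,\qquad H(-\phi)=-H(\phi)^T .
\end{equation}
At $\phi=0$, $\mu=0$, the matrix $\hat A$ is antisymmetric and singular. It therefore has rank at
most $2$, and $H$ vanishes there.

For $x\ne0$ put $R=|M|+|N|$. Let $F=\{e_1,\dots,e_R\}$ be the set of edges crossed by a shortest
lattice path from $0$ to $x$. List the indices $e_1',e_1'',\dots,e_R',e_R''$ as $(y_j,\alpha_j)$,
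$j=1,\dots,2R$. Let $\Omega$ be the direct sum of $R$ blocks
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

\begin{lemma}\label{pf}
Let $s\ne1$ and $t\le1/2$ (the critical value is $t=\sqrt2-1$). Then $C(x)=\Pf W$, where
\begin{equation}\label{W}
W_{jk}=\Omega_{jk}+\frac2{1-t^2}\int_{[-\pi,\pi]^2}
\frac{e^{i\phi\cdot(y_j-y_k)}H_{\alpha_j\alpha_k}(\phi)}{\mu^2+\zeta_1^2+\zeta_2^2}\,
\frac{d\phi}{(2\pi)^2}.
\end{equation}
All principal Pfaffian minors of $W$ are at most $1$ in absolute value.
\end{lemma}

\begin{proof}
The formula is of the type found in \cite{MPW}; for the combinatorics of the minors, cf.
\cite{CCK}. Let $\mathsf E$ be the normalized Berezin integral with the weight
$\exp(\frac12\sum A_{jk}\psi_j\psi_k)$ on $\Lambda$. Then $\mathsf E\psi_j\psi_k=-(A^{-1})_{jk}$,
and Wick's rule holds. For a set of edges $G$, the factor
$\Pi_G=\prod_{e\in G}(1-2t\psi_{e'}\psi_{e''})$ changes $t_e$ into $-t$ on $G$. We claim that
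\begin{equation}\label{le1}
|\mathsf E(\psi_{j_1}\cdots\psi_{j_{2n}}\Pi_G)|\le1 .
\end{equation}
Indeed, expand the weight in the edge terms. All principal Pfaffian minors of $A_0$ of even order
equal $\pm1$. Hence each edge set $P$ contributes $0$ or $\pm t^{|P|}$ to the numerator. It can
contribute only if its vertices of odd degree form the set $Y$ of vertices carrying an odd number
of the indices $j_1,\dots,j_{2n}$. The denominator is $\pm Z$. The sum of $t^{|P|}/Z$ over all
such $P$ is the high-temperature expansion of the expectation of $\prod_{y\in Y}\sigma_y$ in an
Ising model on the vertices of $\Lambda$. This gives \eqref{le1}.

The spins at $0$ and $x$ differ exactly when an odd number of edges of $F$ belong to domain walls.
By \eqref{Z} and Wick's rule, the correlation in $\Lambda$ is $\mathsf E\Pi_F=\Pf W^\Lambda$, where
$W^\Lambda$ is $\Omega$ plus the restriction of $2tA^{-1}$ to our $2R$ indices. More generally,
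take an even subset of these indices. Let $G$ consist of the edges with both indices in the
subset, and let $j_1,\dots,j_{2n}$ be its remaining elements. The corresponding Pfaffian minor of
$W^\Lambda$ equals $\pm(2t)^n\mathsf E(\psi_{j_1}\cdots\psi_{j_{2n}}\Pi_G)$, which is at most $1$
in absolute value.

Finally, by \eqref{le1}, the entries of $A^{-1}$ are bounded uniformly in $\Lambda$. Any limit of
them as $\Lambda$ exhausts the plane is a bounded right inverse of $A$ on the whole lattice. For
$s\ne1$ the symbol is invertible by \eqref{det}, so $A$ has a convolution inverse with an
exponentially decaying kernel. The limit must coincide with it, which gives \eqref{W}.
\end{proof}

\subsection{Form factors}
For $s\ne1$ and $N\ge1$,
\begin{equation}\label{ff}
C(x)=\xi\psum_n\frac1{n!}\int_{[-\pi,\pi]^n}
\prod_{j<k}\left(\frac{\sin\frac12(\phi_j-\phi_k)}{\sinh\frac12(\gamma_j+\gamma_k)}\right)^2
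\prod_{j=1}^n\frac{e^{iM\phi_j-N\gamma_j}\,d\phi_j}{2\pi\sinh\gamma_j},
\end{equation}
where $\gamma_j>0$ and $\cosh\gamma_j=s+s^{-1}-\cos\phi_j$. This is the expansion of \cite{WMTB}
in the product form of \cite{PT,Ya}; see also \cite{Pa,Ni} and \cite[Appendix A]{TW14}.

The integrals are invariant under $s\to1/s$, so we may take $q>0$ while transforming them. Let
$K$, $K'$ be the complete elliptic integrals of modulus $k=s^2$. Then $q=e^{-L}$, where
$L=\pi K/K'$, and Jacobi's imaginary transformation gives
\begin{equation}\label{h}
h(\theta):=\sqrt k\,\mathrm{sn}\frac{K'\theta}\pi=\tanh\frac\theta2\prod_{n=1}^\infty
\frac{(1-q^{2n}e^\theta)(1-q^{2n}e^{-\theta})}{(1+q^{2n}e^\theta)(1+q^{2n}e^{-\theta})}.
\end{equation}
We use Onsager's elliptic substitution in the form \cite[(3.3), (3.12), (3.19)]{ONGP}, where the
variable is $2K+2K'\theta/\pi$. It maps $-L\le\theta\le L$ onto $-\pi\le\phi\le\pi$, with
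\[
e^{-\gamma}=|h_1|^2,\qquad e^{i\phi}=\overline{h_1}/h_1,\qquad h_1=h(L+\theta+i\pi/4),\qquad
\frac{d\phi}{\sinh\gamma}=2h'(0)\,d\theta ,
\]
and it turns the squared ratio in \eqref{ff} into $h(\theta_j-\theta_k)^2$. From now on $a$ and $b$
denote odd integers. Taking logarithms in \eqref{h}, we obtain
\begin{gather*}
\gamma=8\sum_{a\ge1}\frac{q^a\cos(a\pi/4)}{a(1-q^{2a})}\cosh a\theta,\qquad
\phi=8\sum_{a\ge1}\frac{q^a\sin(a\pi/4)}{a(1-q^{2a})}\sinh a\theta,\\
h(\theta)=\tanh\frac\theta2\,\exp\Bigl(-\sum_{a\ge1}\lambda_a\cosh a\theta\Bigr),\qquad
\lambda_a=\frac{4q^{2a}}{a(1-q^{2a})}.
\end{gather*}
In particular, $2h'(0)=\exp(-\sum\lambda_a)$. Set
\[
I_a=\sum_{j=1}^ne^{a\theta_j},\qquad \cE=I_1+I_{-1},\qquad
u=\bar v=\frac{|m|}2(N-iM)=\frac r2e^{-i\vp}.
\]
Since $2\sum_{j<k}\cosh a(\theta_j-\theta_k)=I_aI_{-a}-n$, formula \eqref{ff} becomes, for either
sign of $q$ and with $L=-\ln|q|$,
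\begin{equation}\label{ff2}
C(x)=\xi\psum_n\frac1{n!}\int_{(-L,L)^n}e^{-uI_1-vI_{-1}-X}\,\Delta(\theta)\,\frac{d\theta}{(2\pi)^n},
\end{equation}
where
\begin{equation}\label{X}
X=\sum_{a=3,7,\dots}\kappa_a(vI_a+uI_{-a})+\sum_{a=5,9,\dots}\kappa_a(uI_a+vI_{-a})
+\sum_{a\ge1}\lambda_aI_aI_{-a},
\end{equation}
\[
\kappa_a=\sqrt2\cos\frac{a\pi}4\cdot\frac{q^{a-1}(1-q^2)}{a(1-q^{2a})}.
\]
Regarding $u$, $v$, $I_a$ as independent of $m$, write
\begin{equation}\label{Xj}
e^{-X}=\sum_{j=0}^\infty m^{2j}X_j .
\end{equation}
Then $X_0=1$, and the $X_j$ are polynomials in $u$, $v$, $I_a$ with rational coefficients.

We need two estimates. By \eqref{h}, $\gamma$ is the sum of the quantities
$\ln\frac{1+\sqrt2z+z^2}{1-\sqrt2z+z^2}\ge\sqrt2z$ over $z=|q|^{2n+1}e^{\pm\theta}\in(0,1]$,
$n\ge0$. Hence $\sum_j\gamma_j\ge\sqrt2|q|\cE$. Since also $\lambda_aI_aI_{-a}\ge0$, it follows that
\begin{equation}\label{est1}
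\bigl|e^{-uI_1-vI_{-1}-X}\bigr|\le e^{-r\cE/8}\quad\text{on }(-L,L)^n,
\qquad N\ge|M|,\quad|q|\le1/2 .
\end{equation}
Next, $(r\cE)^ke^{-r\cE/16}$ is bounded for each $k\ge0$. Therefore, with $K_0$ the Bessel function,
\begin{equation}\label{est2}
\sum_{n\ge1}\frac1{n!}\int_{\mathbb R^n}(r\cE)^ke^{-r\cE/8}\frac{d\theta}{(2\pi)^n}
=O\bigl(e^{K_0(r/8)/\pi}-1\bigr)=O\bigl(r^{-1}e^{-r/10}\bigr),\qquad r>0 .
\end{equation}

\section{Differential identities}\label{diff}

Fix the sign $\pm$ and drop it from the notation. For a polynomial $P$ in the $I_a$, and for
independent variables $u$, $v$ with positive real parts, set
\[
\langle P\rangle=\psum_n\frac1{n!}\int_{\mathbb R^n}P\,e^{-uI_1-vI_{-1}}\,\Delta(\theta)\,
\frac{d\theta}{(2\pi)^n}.
\]
The series converges by \eqref{est2}, since $0\le\Delta\le1$ and $|I_a|\le\cE^{|a|}$. A common shift
of the $\theta_j$ (for $u,v>0$) and analytic continuation show that $\langle1\rangle=\Phi(r)$, where
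$r=2\sqrt{uv}$. We write
\[
w=uv=\frac{r^2}4,\qquad D=w\partial_w=\frac r2\,\partial_r .
\]
By \eqref{est2}, for every $k\ge0$,
\begin{equation}\label{DPhi}
D^k\bigl(\Phi(r)-\Phi(\infty)\bigr)=O\bigl(r^{-1}e^{-r/10}\bigr),\qquad r>0 .
\end{equation}
Clearly $\langle I_1P\rangle=-\partial_u\langle P\rangle$ and
$\langle I_{-1}P\rangle=-\partial_v\langle P\rangle$. Insertions of the higher $I_a$ correspond to
the higher flows of the hierarchy studied in \cite{TW96}. We remove them by an integration by parts,
familiar as the loop equation of the $O(n)$ matrix model \cite{Ko}.

\begin{proposition}\label{loop}
Let $k\ge1$, and let $\delta_k$ be the derivation defined by $\delta_kI_a=aI_{a+2k}$. Then
\begin{equation}\label{loopeq}
u\langle I_{2k+1}P\rangle=v\langle I_{2k-1}P\rangle
+2\sum_{\substack{a+b=2k\\ a,b>0}}\langle I_aI_bP\rangle+\langle\delta_kP\rangle .
\end{equation}
The identity obtained by the exchange $u\leftrightarrow v$, $I_a\leftrightarrow I_{-a}$ also holds.
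\end{proposition}

\begin{proof}
Put $z_j=e^{\theta_j}$. The integral of
$\sum_j\partial_{\theta_j}(z_j^{2k}Pe^{-uI_1-vI_{-1}}\Delta)$ over $\mathbb R^n$ is zero. The
derivative of $P$ gives $\delta_kP$. The derivatives of $z_j^{2k}$ and of the exponential produce the
factor $2k\sum_jz_j^{2k}-uI_{2k+1}+vI_{2k-1}$. The derivative of $\Delta$ produces the factor
\[
4\sum_{j<l}z_jz_l\frac{z_j^{2k}-z_l^{2k}}{z_j^2-z_l^2}
=2\sum_{\substack{a+b=2k\\ a,b>0}}I_aI_b-2k\sum_jz_j^{2k}.
\]
The even power sums cancel, and \eqref{loopeq} follows. The second identity is obtained by
$\theta\to-\theta$.
\end{proof}

Assign the \emph{charges} $1$, $-1$, $-a$ to $u$, $v$, $I_a$, respectively.

\begin{proposition}\label{ops}
Let $u=\bar v=\frac r2e^{-i\vp}$, $|\vp|<\pi/2$. If $P$ is a monomial in $u,v,I_a$ of charge $\ell$,
then $\langle P\rangle$ is $e^{-i\ell\vp}$ times a function of $r$. For $j\ge1$,
\begin{equation}\label{Dj}
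\langle X_j\rangle=\cD_j\Phi,\qquad
\cD_j=\sum_{k=0}^j\sum_nw^{-k}\cos(4n\vp)\,P_{jkn}(D)\,D ,
\end{equation}
where the sum is finite and the $P_{jkn}$ are polynomials with rational coefficients, the same for
both signs. The operator $\cD_1$ is given by \eqref{D1}.
\end{proposition}

\begin{proof}
Let $P=I_{a_1}\cdots I_{a_l}$, $l\ge1$, and $\|P\|=\sum|a_j|$. We claim that $\langle P\rangle$ is a
rational linear combination of terms $u^cv^dD^{e}\Phi$ with
\[
e\ge1,\qquad c-d=-\sum a_j,\qquad -\|P\|\le c+d\le-l .
\]
If all $a_j=\pm1$, this follows by differentiating $\Phi$. Otherwise apply Proposition \ref{loop} to
a factor with $|a_j|\ge3$, and divide by $u$ or $v$. The monomials on the right have norm at most
$\|P\|-1$. They are of three kinds: $l$ factors, with norm $\|P\|-2$ and coefficient $(v/u)^{\pm1}$;
$l+1$ factors, with coefficient $1/u$ or $1/v$; and $l-1\ge1$ factors, with coefficient $1/u$ or
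$1/v$. Charge is conserved in each case. The claim follows by induction on $\|P\|$.

Every monomial in \eqref{X} has charge divisible by $4$. Moreover, $\kappa_a=O(m^{a-1})$ and
$\lambda_a=O(m^{2a})$. Hence $\langle X_j\rangle$ is a combination of terms $u^cv^dD^e\Phi$ with
$e\ge1$, $c-d\in4\mathbb Z$, and $-2j\le c+d\le0$. It is symmetric in $u$ and $v$, and averaging over
this symmetry gives \eqref{Dj}.

Finally, $X_1=-\frac18I_1I_{-1}+\frac1{96}(vI_3+uI_{-3})$, while \eqref{loopeq} gives
\begin{equation}\label{I3}
u\langle I_3\rangle=(2\partial_u^2-v\partial_u)\Phi,\qquad
v\langle I_{-3}\rangle=(2\partial_v^2-u\partial_v)\Phi .
\end{equation}
This yields \eqref{D1}.
\end{proof}

We use \eqref{Dj} to define $\cD_j\Phi$ for all $\vp$.

\section{Asymptotics of the correlation function in two regions}\label{regions}

Let $\cV_Q$ be the linear span of the functions
\[
m^l\ln^p|m|,\qquad 0\le l<Q,\quad 0\le p\le\sqrt l,
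\]
on $\mathbb R\setminus\{0\}$. This space is finite-dimensional and invariant under dilations, and its
elements are bounded near zero. By \eqref{xi}, $\xi=|m|^{1/4}\xi_0(m)$, where $\xi_0$ is analytic and
nonzero at $m=0$. Set
\[
\wt C(x;m)=C(x)/\xi_0(m).
\]

\subsection{Short distances}

\begin{proposition}\label{inner}
For every $x$ and $Q$ there is a function $g_{x,Q}\in\cV_Q$ such that, for any fixed $B$,
\[
\wt C(x;m)=g_{x,Q}(m)+O(|m|^{Q/2}),\qquad m\to0,
\]
uniformly for $|x|\le B|m|^{-1/10}$.
\end{proposition}

\begin{proof}
The case $x=0$ is trivial. For $x\ne0$ we use Lemma \ref{pf}. Below, $c$ denotes small positive
constants independent of $x$.

\emph{Step 1. The logarithm in $W$.} Put $\delta=1/(2R)$ and
\[
f_{jk}(\zeta,\mu)=\frac2{1-t^2}\,e^{i\phi\cdot(y_j-y_k)}H_{\alpha_j\alpha_k}(\phi)\,
\frac{d\phi_1}{d\zeta_1}\frac{d\phi_2}{d\zeta_2}.
\]
Since $|y_j-y_k|=O(R)$, this function is analytic and uniformly bounded for complex
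$|\zeta_1|,|\zeta_2|\le2\delta$, $|\mu|\le c$. Its mean $\bar f(z)$ over the circle
$\zeta=\sqrt z(\cos\theta,\sin\theta)$ is analytic and bounded for $|z|\le4\delta^2$. The disc
$\zeta_1^2+\zeta_2^2<\delta^2$ contributes to \eqref{W} the amount
\[
\frac1{4\pi}\int_0^{\delta^2}\frac{\bar f(z)\,dz}{z+\mu^2}
=\frac1{4\pi}\int_0^{\delta^2}\frac{\bar f(z)-\bar f(-\mu^2)}{z+\mu^2}\,dz
+\frac{\bar f(-\mu^2)}{4\pi}\left(\ln(\delta^2+\mu^2)-2\ln|\mu|\right).
\]
The contribution of the complement of the disc is analytic and $O(\ln2R)$ for $|\mu|\le c/R$. Since
$\ln(\mu/m)$ is analytic, we conclude that
\begin{gather}
W=W^0(m)+W^1(m)\ln|m|,\notag\\
W^1_{jk}=-\frac1{(2\pi)^2}\int_0^{2\pi}f_{jk}(i\mu\cos\theta,i\mu\sin\theta,\mu)\,d\theta,\label{W1}
\end{gather}
where the entries of $W^0$ and $W^1$ are analytic and $O(R)$ for $|m|\le c/R$. Both matrices are
antisymmetric, because $W$ is. Also $W^1(0)=0$, because $H$ vanishes at $\phi=0$, $\mu=0$.

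\emph{Step 2. A uniform bound.} We have $W\to W^0(0)$ as $m\to0$. Hence all principal Pfaffian minors
of $W^0(0)$ are at most $1$ in absolute value. For complex $|m|,|z|\le cR^{-4}$, the Schwarz lemma
shows that the entries of
\[
T=W^0(m)-W^0(0)+zW^1(m)/m
\]
are at most $R^{-2}$ in absolute value. Expanding the Pfaffian of a sum in complementary minors, we
obtain
\[
\bigl|\Pf(W^0(0)+T)\bigr|\le\sum_{k\ge0}\binom{2R}{2k}(2k-1)!!\,R^{-2k}\le e^2 .
\]
Apply Cauchy's estimates to $\Pf(W^0(0)+T)/\xi_0(m)$ in this polydisc, and then set $z=m\ln|m|$. This
gives
\begin{equation}\label{conv}
\wt C(x;m)=\sum_{l\ge0}\sum_{p=0}^lc_{lp}(x)\,m^l\ln^p|m|,\qquad c_{lp}(x)=O\bigl((R^4/c)^l\bigr).
\end{equation}
If $|x|\le B|m|^{-1/10}$ and $m$ is small, then $R^4\bigl|m\ln|m|\bigr|/c\le|m|^{1/2}$. The terms with
$l\ge Q$ therefore add up to $O(|m|^{Q/2})$.

\emph{Step 3. The powers of the logarithm.} It remains to show that $c_{lp}(x)=0$ for $l<p^2$. By the
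same expansion in minors, it suffices to prove that, for fixed $x$, every $2p\times2p$ minor of $W^1$
is $O(\mu^{2p^2})$ as $\mu\downarrow0$.

Parametrize the cone $\mu^2+\zeta_1^2+\zeta_2^2=0$ by
\[
\mu=z_1z_2,\qquad\zeta_1=\frac i2(z_1^2+z_2^2),\qquad\zeta_2=\frac12(z_1^2-z_2^2).
\]
Then $H$ becomes a matrix over the ring of germs of analytic functions of $z=(z_1,z_2)$, which is a
unique factorization domain. It is even in $z$, and it has rank one because $\det\hat A=0$. Hence
$H=gUV^T$, where $g$ is a scalar and each of the vectors $U$, $V$ has coprime entries. These vectors
are unique up to units. By \eqref{H}, $g$ divides both $z_1^2-z_2^2$ and $z_1^2+z_2^2$. So $g$ is a
unit, and we may take $g=1$.

The matrix $H$ vanishes to order exactly $2$ at $z=0$. The map $z\to(iz_1,-iz_2)$ fixes $\mu$ and
sends $\phi$ to $-\phi$. By \eqref{H}, it takes $U$ to a unit multiple of $V$. Thus $U$ and $V$ vanish
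to the same order, which must be $1$. Since $H$ is even, $U(-z)=\epsilon(z)U(z)$ for a unit $\epsilon$,
and the linear terms show that $\epsilon(0)=-1$. Replacing $U$ with the unit multiple
$\frac12(1-\epsilon)U$, and adjusting $V$, we make $U$ odd. Then $V$ is odd as well.

The other factors in $f_{jk}$ are even in $z$ and separate in $j$ and $k$. So on the cone
$f_{jk}=U_j^*(z)V_k^*(z)$, where $U_j^*$ and $V_k^*$ are odd. The circle in \eqref{W1} is
$z=\sqrt\mu\,(e^{i\theta/2},e^{-i\theta/2})$. On this circle an odd germ is a Fourier series in
$e^{in\theta/2}$, $n$ odd, whose $n$th coefficient is $O(\mu^{|n|/2})$. Hence $W^1$ is a sum over odd
$n$ of matrices of rank at most one and of size $O(\mu^{|n|})$. The terms with $|n|>2p^2$ add up to
$O(\mu^{2p^2})$. By the Cauchy-Binet formula, a $2p\times2p$ minor of the sum of the remaining terms
is $O(\mu^d)$ with $d=2(1+3+\dots+(2p-1))=2p^2$.
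\end{proof}

\subsection{Large distances}

\begin{proposition}\label{outer}
For every $J\ge1$, uniformly in $x\ne0$ and in small $m\ne0$,
\begin{equation}\label{out}
\frac{C(x)}\xi=\sum_{j<J}m^{2j}(\cD_j\Phi_\pm)(r,\vp)+O\bigl(|x|^{-2J}r^{-1}e^{-r/10}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Both sides are invariant under rotation by $\pi/2$, so let $N\ge|M|$. Then
$|e^{-uI_1-vI_{-1}}|\le e^{-r\cE/4}$. The term $n=0$ in \eqref{ff2} equals $1$ and needs no expansion.
Let $n\ge1$, so that $\cE\ge2$, and fix $u$, $v$, and $\theta\in\mathbb R^n$.

Since $|I_{\pm a}|\le\cE^a$, the function $X$ in \eqref{X} is analytic in $m$ in the disc
$|m|\le\delta/\cE$ for a small absolute constant $\delta$. In this disc $X=O(\delta^2(1+r\cE))$,
uniformly in $n$. Choose $\delta$ so that $e^{-X}=O(e^{r\cE/8})$ there. Cauchy's estimates give
\[
X_j=O\bigl(\cE^{2j}e^{r\cE/8}\bigr),\qquad
e^{-X}-\sum_{j<J}m^{2j}X_j=O\bigl((m\cE)^{2J}e^{r\cE/8}\bigr)\quad\text{if }|m|\cE\le\delta/2 .
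\]
Let $\mathbf 1$ be the indicator of $(-L,L)^n$. It equals $1$ when $|m|\cE\le\delta/2$. We claim that,
on all of $\mathbb R^n$ and uniformly in $n$,
\[
e^{-uI_1-vI_{-1}}\Bigl(\mathbf 1\,e^{-X}-\sum_{j<J}m^{2j}X_j\Bigr)
=O\bigl((m\cE)^{2J}e^{-r\cE/8}\bigr).
\]
For $|m|\cE\le\delta/2$ this has just been shown. For $|m|\cE>\delta/2$ each term obeys the bound
separately, the first one by \eqref{est1}. Now $(m\cE)^{2J}=|x|^{-2J}(r\cE)^{2J}$, and \eqref{out}
follows from \eqref{ff2}, \eqref{est2} and \eqref{Dj}.
\end{proof}

\section{Matching and summation. Proof of Theorems \ref{main} and \ref{corr}}\label{match}

\subsection{Matching}
The cutoff between the two regions has to move with $m$. The following lemma removes the resulting
dependence of the coefficients on the cutoff.

\begin{lemma}\label{patch}
Let $S$ and $Q$ be positive integers. Suppose that for every small $\ep>0$ there is $f_\ep\in\cV_Q$
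such that $f-f_\ep=O(\ep^S)$ uniformly for $\ep/4\le|m|\le\ep$. Then $f=g+O(|m|^{S-1})$ as $m\to0$
for some $g\in\cV_S$.
\end{lemma}

\begin{proof}
Let $\ep_n=2^{-n}$, and let $b^{(n)}_{lp}$ be the coefficients of $f_{\ep_n}$. The difference
$f_{\ep_{n+1}}-f_{\ep_n}$ is $O(\ep_n^S)$ for $\ep_n/4\le|m|\le\ep_n/2$. All norms on $\cV_Q$ are
equivalent, so its coefficients in the basis $(m/\ep_n)^l\ln^p|m/\ep_n|$ are $O(\ep_n^S)$. Hence
\[
b^{(n+1)}_{lp}-b^{(n)}_{lp}=O(\ep_n^{S-l}n^Q).
\]
For $l<S$ the sequence $b_{lp}^{(n)}$ converges, with error $O(\ep_n^{S-l}n^Q)$. For $l\ge S$ it is
$O(\ep_n^{S-l}n^{Q+1})$. Let $g\in\cV_S$ have the limits as its coefficients. Then
$f-g=O(\ep_n^Sn^{2Q+1})$ for $\ep_n/4\le|m|\le\ep_n$.
\end{proof}

Combine the two phases into one function of $y\in\mathbb R\setminus\{0\}$:
\[
\Psi_j(y,\vp)=|y|^{2j+1/4}(\cD_j\Phi_\pm)(|y|,\vp),\qquad\pm y>0 .
\]
Then
\begin{equation}\label{Psi}
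|m|^{1/4}m^{2j}(\cD_j\Phi_\pm)(r,\vp)=|x|^{-2j-1/4}\Psi_j(m|x|,\vp).
\end{equation}

\begin{lemma}\label{small}
As $y\to0$, each $\Psi_j$ has an asymptotic expansion in the functions $y^l\ln^p|y|$, $p^2\le l$, the
same for both signs of $y$. Its coefficients are trigonometric polynomials in $\vp$, and it can be
differentiated term by term.
\end{lemma}

\begin{proof}
For $j=0$ expansions of this kind are classical \cite{WMTB,MTW,Tr}; we derive the precise statement.
Take $x=(0,N)$ and $m=y/N$ in \eqref{out}. For $|y|$ small,
\[
N^{1/4}\wt C((0,N);y/N)=\sum_{j<J}N^{-2j}\Psi_j(y,0)+O(N^{-2J}|y|^{-1}).
\]
Choose numbers $\omega_1,\dots,\omega_J$ with $\sum_k\omega_kk^{-2j}=\delta_{j0}$ for $0\le j<J$. Then
\[
\Psi_0(y)=\sum_{k=1}^J\omega_k(kN)^{1/4}\,\wt C\bigl((0,kN);y/(kN)\bigr)+O(N^{-2J}|y|^{-1}).
\]
For $\ep/4\le|y|\le\ep$ take $N=\lceil\ep^{-1/10}\rceil$. Proposition \ref{inner} applies to each term.
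Thus $\Psi_0$ differs from an element of $\cV_Q$ by $O(\ep^{Q/2-1}+\ep^{J/5-1})$ on this set. Since $J$
and $Q$ are arbitrary, Lemma \ref{patch} gives the expansion of $\Psi_0$.

Consider a remainder of this expansion which is $O(|y|^S)$. By \eqref{DPhi}, its derivative of order
$2k$ with respect to $\ln|y|$ is $O(|y|^{-1})$. By interpolation on intervals of unit length in
$\ln|y|$, its derivative of order $k$ is $O(|y|^{(S-1)/2})$. As $S$ is arbitrary, termwise
differentiation is justified.

By \eqref{Dj}, $\Psi_j$ is a finite sum of terms $y^{2(j-k)}\cos(4n\vp)P(y\partial_y)\Psi_0$, where
$k\le j$ and $P$ is a polynomial. The lemma follows for all $j$.
\end{proof}

Lemma \ref{small} and \eqref{DPhi} imply that, for all $y\ne0$ and each $k\ge0$,
\begin{equation}\label{Psibd}
(y\partial_y)^k\bigl(\Psi_j(y,\vp)-\delta_{j0}|y|^{1/4}\Phi_\pm(\infty)\bigr)=O(e^{-|y|/20}).
\end{equation}
The same bound holds for the derivatives in $\vp$.

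\subsection{The uniform expansion}
We now prove Theorem \ref{corr}. By \eqref{Psi}, we must show that
\begin{equation}\label{RJ}
\mathcal R(m):=\wt C(x;m)-\sum_{j<J}|x|^{-2j-1/4}\Psi_j(m|x|,\vp)
=O\bigl(|x|^{-2J-1/4}e^{-r/20}\bigr).
\end{equation}
Fix a small $m_0>0$ and put $\ep=m_0|x|^{-10}$.

If $\ep/2\le|m|\le m_0$, then $r^{-1}=O(|x|^9)$. Use \eqref{out} with $J+5$ in place of $J$. Its error
term satisfies the bound in \eqref{RJ}, and so do the five extra terms, by \eqref{Psibd}.

If $0<|m|\le\ep$, then $|x|\le|m|^{-1/10}$ and $r\le|m|^{9/10}$. Take $Q=J+3$. By Proposition
\ref{inner} and Lemma \ref{small}, there is $g\in\cV_Q$, depending on $x$, such that
\[
\mathcal R(m)-g(m)=O(|m|^{Q/2})=O(|x|^{-5Q}),\qquad0<|m|\le\ep .
\]
By the first case, $g=O(|x|^{-2J-1/4})$ for $\ep/2\le|m|\le\ep$. Dilation invariance and the
equivalence of norms on $\cV_Q$ give
\[
\sup_{0<|m|\le\ep}|g|\le c_Q\sup_{\ep/2\le|m|\le\ep}|g|,
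\]
with $c_Q$ independent of $\ep$. This proves \eqref{RJ}, and with Proposition \ref{ops} it completes
the proof of Theorem \ref{corr}.

\subsection{Summation over the lattice}
A bar will denote the mean over $\vp\in[0,2\pi]$. Set
\begin{equation}\label{dj}
d_j^\pm=\fp\int_0^\infty\Bigl(\overline{\cD_j\Phi_\pm}-\delta_{j0}\Phi_\pm(\infty)\Bigr)\,dw .
\end{equation}
By Lemma \ref{small}, the exponents of $r$ in the expansion of $\cD_j\Phi_\pm$ at zero are never
integers. Finite parts involving these functions therefore allow rescaling of the variable, and
integration by parts with no boundary term at zero.

Fix $S\ge1$, and put $J=5S+1$, $Q=2J$. Let $\ep/4\le|m|\le\ep$ and $\rho=\ep^{-1/10}$. Let $\eta$ be a
smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By \eqref{RJ},
\begin{equation}\label{split}
\frac{\chi(\kk)}{\xi_0}=\sum_xe^{i\kk\cdot x}\eta(|x|/\rho)\wt C(x;m)
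+\sum_{j<J}\sum_xe^{i\kk\cdot x}g_j(x)+O(\rho^{2-2J}),
\end{equation}
where
\[
g_j(x)=\bigl(1-\eta(|x|/\rho)\bigr)|x|^{-2j-1/4}\Psi_j(m|x|,\vp)
-\delta_{j0}|m|^{1/4}\Phi_\pm(\infty).
\]
The error term is $O(\ep^S)$. By Proposition \ref{inner}, the first sum differs from an element of
$\cV_Q$ by $O(\rho^2\ep^{Q/2})=O(\ep^S)$.

By \eqref{Psibd}, $g_j$ is a Schwartz function on $\mathbb R^2$, and its derivatives of order $k$ are
$O((\rho+|x|)^{-k})$ uniformly in $m$. Its Fourier transform at $\zeta\ne0$ is therefore
$O(\rho^{2-k}|\zeta|^{-k})$ for every $k\ge3$. The Poisson summation formula gives
\[
\sum_xe^{i\kk\cdot x}g_j(x)=\delta_\kk\int_{\mathbb R^2}g_j(x)\,dx+O(\ep^S),
\]
where $\delta_\kk=1$ if $\kk\in2\pi\mathbb Z^2$, and $\delta_\kk=0$ otherwise. Separating the part
containing $\eta$, we obtain
\[
\int_{\mathbb R^2}g_j\,dx=4\pi d_j^\pm|m|^{2j-7/4}
-2\pi\rho^{7/4-2j}\,\fp\int_0^2\eta(z)z^{3/4-2j}\,\overline{\Psi_j}(m\rho z)\,dz .
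\]
In the last integral, insert the terms with $l<Q$ of the expansion from Lemma \ref{small}. They give an
element of $\cV_Q$ as a function of $m$, the same for both signs. The remainder is $O(|m\rho z|^{Q-1})$.
Its integral converges because $Q=2J$, and it contributes $O(\rho^{7/4}(\ep\rho)^{Q-1})=O(\ep^S)$.

We have shown that the function
\[
f(m)=\frac{\chi(\kk)}{\xi_0}-4\pi\delta_\kk\sum_{j<J}d_j^\pm|m|^{2j-7/4},
\]
which does not depend on $\ep$, satisfies the hypothesis of Lemma \ref{patch}. Since $S$ is arbitrary,
\begin{equation}\label{chim}
\chi(\kk)\sim\delta_\kk\,\frac{4\pi\xi}{m^2}\sum_{j\ge0}d_j^\pm m^{2j}
+\xi_0(m)\sum_{l\ge0}\sum_{p\le\sqrt l}b'_{lp}(\kk)\,m^l\ln^p|m| ,
\end{equation}
with $b'_{lp}(\kk)$ independent of the sign of $m$. The ratio $m/\tau$ is analytic and positive near
$\tau=0$, so the second series keeps its form when it is rewritten in terms of $\tau$. By \eqref{xi},
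the first series is
\begin{equation}\label{scal}
2\sqrt2\,\pi\,|\tau|^{-7/4}s^{-1/2}\cdot(1+\tau^2)^{1/8}\,\frac{2\tau^2}{m^2}\sum_{j\ge0}d_j^\pm m^{2j}.
\end{equation}

We again drop the sign from the notation. Definition \eqref{nu} reads
$\nu_k=-\fp\int_0^\infty w^{-k}D\Phi\,dw$. Integration by parts gives $d_0=\nu_0$, which is positive
by \eqref{Phi}. It also gives, for any polynomial $P$,
\begin{equation}\label{mellin}
\fp\int_0^\infty w^{-k}P(D)D\Phi\,dw=-P(k-1)\,\nu_k .
\end{equation}
By \eqref{Dj}, each $d_j$ is thus a rational linear combination of $\nu_0,\dots,\nu_j$, the same for both
signs. Finally, $m^2=2\tau^2+\cdots$ is a power series in $\tau^2$ with rational coefficients. This
proves Theorem \ref{main}, apart from the values \eqref{first}.

\subsection{The first coefficients}
Only monomials of charge zero survive the averaging over $\vp$. By \eqref{X}, the part of $e^{-X}$ of
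charge zero is
\begin{equation}\label{neutral}
e^{-\lambda_1I_1I_{-1}}\bigl(1+\kappa_3^2\,wI_3I_{-3}\bigr)
+\kappa_3\kappa_5\bigl(u^2I_5I_{-3}+v^2I_{-5}I_3\bigr)-\lambda_3I_3I_{-3}+O(q^8).
\end{equation}
Let $\Theta=\langle I_3I_{-3}\rangle$. Identity \eqref{loopeq} with $k=1$ and $P=I_{-3}$ gives
\[
u\Theta=(2\partial_u^2-v\partial_u)\langle I_{-3}\rangle+3\partial_v\Phi .
\]
Substituting \eqref{I3}, we find
\[
\Theta=w^{-1}(D+4)D\Phi-4w^{-2}D^3\Phi+4w^{-3}(D-1)^2D^2\Phi .
\]
Hence, by \eqref{mellin} and with $C_6$ defined by \eqref{C6},
\[
\vartheta:=\fp\int_0^\infty\Theta\,dw=4(\nu_2-\nu_1-2\nu_3)=4608\,\nu_0C_6,\qquad
\fp\int_0^\infty w\Theta\,dw=-3\nu_0 .
\]
On functions of $w$ we have $\partial_u\partial_v=w^{-1}D^2$. It follows that
$\langle(I_1I_{-1})^k\rangle$ has finite part integral $0$ for $k\ge1$. Likewise,
$w\langle I_1I_{-1}I_3I_{-3}\rangle=D^2\Theta$ has finite part integral $\vartheta$. Identity
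\eqref{loopeq} with $k=2$ and $P=I_{-3}$ gives
\[
u^2\langle I_5I_{-3}\rangle=v^2\langle I_{-5}I_3\rangle=w\Theta-4D\Theta+3D\Phi ,
\]
with finite part integral $4\vartheta-6\nu_0$. Substitute these values into \eqref{neutral}, and use
\[
\kappa_3=-\frac{q^2-q^4}3+O(q^8),\quad\kappa_5=-\frac{q^4}5+O(q^6),\quad
\lambda_1=4q^2+O(q^4),\quad\lambda_3=\frac43q^6+O(q^8).
\]
We obtain, as an identity of formal series,
\begin{align*}
\sum_jd_jm^{2j}
&=\nu_0\bigl(1-3\kappa_3^2-12\kappa_3\kappa_5\bigr)
+\vartheta\bigl(8\kappa_3\kappa_5-\lambda_1\kappa_3^2-\lambda_3\bigr)+O(q^8)\\
&=\nu_0\Bigl(1-\frac{q^4}3-\frac{2q^6}{15}\Bigr)-\frac{56}{45}\,\vartheta q^6+O(q^8)\\
&=\nu_0\left(1-\frac{\tau^4}{768}+\Bigl(\frac{13}{10240}-\frac75C_6\Bigr)\tau^6+O(\tau^8)\right),
\end{align*}
where we used $q^2=\tau^2/16-\tau^4/32+O(\tau^6)$. By \eqref{qm} and \eqref{tauq},
\[
(1+\tau^2)^{1/8}\,\frac{2\tau^2}{m^2}=1+\frac{\tau^2}2-\frac{21\tau^4}{256}+\frac{85\tau^6}{2048}+O(\tau^8).
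\]
Multiplying these two series in \eqref{scal} gives \eqref{first}. The proof of Theorem \ref{main} is
complete.

\begin{thebibliography}{99}

\bibitem{AF} A. Aharony, M. E. Fisher, Nonlinear scaling fields and corrections to scaling near
criticality, Phys. Rev. B 27 (1983), 4394--4400.

\bibitem{BMW} E. Barouch, B. M. McCoy, T. T. Wu, Zero-field susceptibility of the two-dimensional Ising
model near $T_c$, Phys. Rev. Lett. 31 (1973), 1409--1411.

\bibitem{CGNP} Y. Chan, A. J. Guttmann, B. G. Nickel, J. H. H. Perk, The Ising susceptibility scaling
function, J. Stat. Phys. 145 (2011), 549--590; arXiv:1012.5272.

\bibitem{CCK} D. Chelkak, D. Cimasoni, A. Kassel, Revisiting the combinatorics of the 2D Ising model,
Ann. Inst. Henri Poincar\'e D 4 (2017), 309--385.

\bibitem{CIM} D. Chelkak, K. Izyurov, R. Mahfouf, Universality of spin correlations in the Ising model on
isoradial graphs, Ann. Probab. 51 (2023), 840--898.

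\bibitem{CIK} T. Claeys, A. Its, I. Krasovsky, Emergence of a singularity for Toeplitz determinants and
Painlev\'e V, Duke Math. J. 160 (2011), 207--262.

\bibitem{DIK} P. Deift, A. Its, I. Krasovsky, On the asymptotics of a Toeplitz determinant with
singularities, MSRI Publications 65 (2014), 93--146.

\bibitem{DIKrev} P. Deift, A. Its, I. Krasovsky, Toeplitz matrices and Toeplitz determinants under the
impetus of the Ising model: some history and some recent results, Comm. Pure Appl. Math. 66 (2013),
1360--1438.

\bibitem{Ehr} T. Ehrhardt, A status report on the asymptotic behavior of Toeplitz determinants with
Fisher-Hartwig singularities, Oper. Theory Adv. Appl. 124 (2001), 217--241.

\bibitem{Kong} X.-P. Kong, Wave-vector dependent susceptibility of the two-dimensional Ising model,
Ph.D. thesis, SUNY Stony Brook, 1987.

\bibitem{KAP} X.-P. Kong, H. Au-Yang, J. H. H. Perk, New results for the susceptibility of the
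two-dimensional Ising model at criticality, Phys. Lett. A 116 (1986), 54--56.

\bibitem{Ko} I. K. Kostov, $O(n)$ vector model on a planar random lattice: spectrum of anomalous
dimensions, Mod. Phys. Lett. A 4 (1989), 217--226.

\bibitem{MTW} B. M. McCoy, C. A. Tracy, T. T. Wu, Painlev\'e functions of the third kind, J. Math. Phys.
18 (1977), 1058--1092.

\bibitem{MW} B. M. McCoy, T. T. Wu, The two-dimensional Ising model, Harvard University Press, 1973.

\bibitem{MPW} E. W. Montroll, R. B. Potts, J. C. Ward, Correlations and spontaneous magnetization of the
two-dimensional Ising model, J. Math. Phys. 4 (1963), 308--322.

\bibitem{Ni} B. Nickel, On the singularity structure of the 2D Ising model susceptibility, J. Phys. A 32
(1999), 3889--3906; Addendum, J. Phys. A 33 (2000), 1693--1711.

\bibitem{ONGP} W. P. Orrick, B. Nickel, A. J. Guttmann, J. H. H. Perk, The susceptibility of the square
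lattice Ising model: new developments, J. Stat. Phys. 102 (2001), 795--841; arXiv:cond-mat/0103074.

\bibitem{Pa} J. Palmer, Planar Ising correlations, Birkh\"auser, 2007.

\bibitem{PT} J. Palmer, C. A. Tracy, Two-dimensional Ising correlations: convergence of the scaling limit,
Adv. Appl. Math. 2 (1981), 329--388.

\bibitem{Tr} C. A. Tracy, Asymptotics of a $\tau$-function arising in the two-dimensional Ising model,
Comm. Math. Phys. 142 (1991), 297--311.

\bibitem{TW96} C. A. Tracy, H. Widom, Fredholm determinants and the mKdV/sinh-Gordon hierarchies, Comm.
Math. Phys. 179 (1996), 1--10.

\bibitem{TW14} C. A. Tracy, H. Widom, On the singularities in the susceptibility expansion for the
two-dimensional Ising model, J. Stat. Phys. 156 (2014), 1125--1135; arXiv:1403.3966.

\bibitem{WMTB} T. T. Wu, B. M. McCoy, C. A. Tracy, E. Barouch, Spin-spin correlation functions for the
two-dimensional Ising model: exact theory in the scaling region, Phys. Rev. B 13 (1976), 316--374.

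\bibitem{Ya} K. Yamada, On the spin-spin correlation function in the Ising square lattice and the zero
field susceptibility, Prog. Theor. Phys. 71 (1984), 1416--1418.

\end{thebibliography}

\end{document}
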